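\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\QQ}{\mathrm{Q}}
\begin{document}

\title{Extensions of weakly sofic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The class of weakly sofic groups is closed under extensions. It contains every locally graded group, in particular Thompson's group $\mathbf{F}$ and all one-relator groups. A group is approximable by finite soluble groups if and only if it has no non-trivial finitely generated perfect subgroup. 20E18, 20E26, 20F69.
\end{abstract}

\section{Introduction}

\subsection{The main result}

A \emph{length} on a group $H$ is a function $\ell:H\to[0,1]$ such that $\ell(ab^{-1})$ is a metric on $H$, invariant under left and right multiplication. Let $\C$ be a class of finite groups. A group $\Gamma$ is \emph{$\C$-approximable} if there are numbers $\delta_g>0$ $(1\neq g\in\Gamma)$ with the following property. For each finite set $A\subseteq\Gamma$ and each $\varepsilon>0$ there exist $H\in\C$, a length $\ell$ on $H$ and a map $\phi:\Gamma\to H$ such that $\phi(1)=1$ and
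\begin{equation}\label{approx}
\begin{aligned}
\ell\bigl(\phi(g)\phi(h)\phi(gh)^{-1}\bigr)&\leq\varepsilon && (g,h\in A),\\
\ell(\phi(g))&\geq\delta_g && (1\neq g\in A).
\end{aligned}
\end{equation}
When $\C$ consists of all finite groups, $\Gamma$ is called \emph{weakly sofic}. This notion is due to Glebsky and Rivera \cite{GR}. (They take $\delta_g$ to be constant; by Lemma \ref{crit} below this makes no difference.)

Approximability passes to subgroups. The \emph{extension problem} asks whether $\Gamma$ must be weakly sofic when a normal subgroup $N$ and the quotient $\Gamma/N$ both are. We show that it must, and that much less suffices.

\begin{theorem}\label{main}
Suppose that every non-trivial finitely generated subgroup of $\Gamma$ has a non-trivial weakly sofic quotient. Then $\Gamma$ is weakly sofic.
\end{theorem}

A non-trivial subgroup of $\Gamma$ either lies in $N$ or has non-trivial image in $\Gamma/N$. So we have

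\begin{corollary}\label{ext}
Let $N\vartriangleleft\Gamma$. If $N$ and $\Gamma/N$ are weakly sofic then so is $\Gamma$.
\end{corollary}

A group is \emph{locally graded} if each of its non-trivial finitely generated subgroups has a non-trivial finite quotient. Another special case of Theorem \ref{main} is

\begin{corollary}\label{lg}
Every locally graded group is weakly sofic.
\end{corollary}

These results rest on a comparison between two ways in which a word can depend on a set of relators in finite groups.

\begin{theorem}\label{width}
Let $F$ be a free group of finite rank, $R$ a finite subset of $F$ and $w\in F$. The following are equivalent.
\begin{enumerate}
\item[(a)] There exists $k$ such that, in every finite quotient of $F$, the image of $w$ lies in a subgroup generated by at most $k$ conjugates of images of elements of $R$.
\item[(b)] There exists $f$ such that, in every finite quotient of $F$, the image of $w$ is a product of at most $f$ conjugates of images of elements of $R\cup R^{-1}$.
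\end{enumerate}
\end{theorem}

\subsection{Wider implications}

Corollary \ref{lg} applies to every \emph{locally indicable} group, that is, every group whose non-trivial finitely generated subgroups all map onto $\mathbb{Z}$. Examples are:
\begin{itemize}
\item Thompson's group $\mathbf{F}$, and any group of increasing piecewise linear homeomorphisms of $[0,1]$ (take the slope at the left end of the support of a finitely generated subgroup);
\item the group of increasing $C^1$ diffeomorphisms of $[0,1]$ (\cite{T});
\item torsion-free one-relator groups (\cite{B}, \cite{H2}).
\end{itemize}
One-relator groups with torsion are residually finite \cite{W}, so all one-relator groups are weakly sofic. If $A$ is weakly sofic and $B$ is any subgroup of $A$, the double $A\ast_BA$ is an extension of a free group by $A$, so it is weakly sofic by Corollary \ref{ext}.

Call a class of finite groups \emph{full} if it contains a non-trivial group and is closed under subgroups, quotients and extensions. We prove Theorems \ref{main} and \ref{width} for every full class $\C$ that contains the finite soluble groups, reading `$\C$-approximable' for `weakly sofic' and `quotient in $\C$' for `finite quotient'. For many such classes the approximable groups can then be determined exactly. Write $\alpha(H)$ for the largest degree of an alternating section of $H$.

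\begin{theorem}\label{alpha}
Let $\C$ be a full class containing the finite soluble groups, on which $\alpha$ is bounded. A group is $\C$-approximable if and only if each of its non-trivial finitely generated subgroups has a non-trivial quotient in $\C$.
\end{theorem}

\begin{corollary}\label{sol}
A group is approximable by finite soluble groups if and only if it has no non-trivial finitely generated perfect subgroup.
\end{corollary}

The `only if' half of Corollary \ref{sol} is a theorem of Nikolov, Schneider and Thom \cite{NST}. They also showed that a non-trivial finitely generated weakly sofic group has a non-trivial quotient approximable by the groups $\mathrm{PSL}_n(q)$. Theorem \ref{main} supplies the converse: a group is weakly sofic exactly when each of its non-trivial finitely generated subgroups has such a quotient.

\bigskip

To our knowledge, Corollary \ref{ext} was previously available only under extra hypotheses. The closest result is due to Glebsky \cite{G2}, who proved it when $\Gamma/N$ is residually finite. Brude and Sasyk \cite{BS} proved it when $\Gamma/N$ is amenable, and Hayes and Sale \cite{HS} treated restricted wreath products with a sofic acting group. Our arguments say nothing about the corresponding questions for sofic groups.

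One step of the proof has a counterpart in the paper \cite{NS1} of Nikolov and Segal on power subgroups. To bound the width of $H^q$, they first bound the number of $q$th powers needed to \emph{generate} it, and then apply a theorem on products of commutators with generators. We do the same with conjugates of relators in place of $q$th powers. The point is that membership of a subgroup, unlike membership of a bounded product, can be carried up to a finite covering space.

In \cite{NS1} the bounded generating set is produced by Gasch\"utz's lemma and the solution of the Restricted Burnside Problem. Here it is produced by a tower of coverings (\S\ref{gens}). Towers go back to Papakyriakopoulos, and were applied to equations over locally indicable groups by Howie \cite{H1}; a single step of ours is close in spirit to the wreath product argument of \cite{G2}. The passage from generators to products (\S\ref{prods}) follows \cite{NS1}, \S4. It uses the later commutator theorem of \cite{NS2}, which was first applied to approximation problems in \cite{NST}.

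Theorems \ref{main}--\ref{alpha} depend, through \cite{NS2}, on the classification of finite simple groups. Corollary \ref{lg} and the `if' half of Theorem \ref{alpha} do not: see Proposition \ref{graded}.

\section{Preliminary results}

Throughout, $\C$ is a full class, and $E$ and $F$ are free groups of finite rank. A \emph{$\C$-quotient} of $F$ is an epimorphism $\pi:F\to H$ with $H\in\C$. For a finite set $R\subseteq F$ put
\[
R_\pi=\{1\}\cup\{h^{-1}\pi(r)^{\pm1}h\mid r\in R,\ h\in H\}.
\]
The set of products of $f$ elements of a set $Y$ is denoted $Y^{\ast f}$. We define two subsets of $F$:
\begin{itemize}
\item $w\in\PP(R)$ if there exists $f$ such that $\pi(w)\in R_\pi^{\ast f}$ for every $\C$-quotient $\pi$;
\item $w\in\QQ(R)$ if there exists $k$ such that, for every $\C$-quotient $\pi$, the element $\pi(w)$ lies in a subgroup generated by $k$ elements of $R_\pi$.
\end{itemize}
Thus Theorem \ref{width} asserts that $\PP(R)=\QQ(R)$. We say that $R$ \emph{boundedly generates} $F$ if there exists $m$ such that, for every $\C$-quotient $\pi:F\to H$, the group $H$ is generated by $m$ elements of $R_\pi$.

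\begin{lemma}\label{funct}
\emph{(i)} $\PP(R)$ is a normal subgroup of $F$, and $R\subseteq\PP(R)\subseteq\QQ(R)$.

\emph{(ii)} Let $\lambda:E\to F$ be a homomorphism and $S$ a finite subset of $E$ with $\lambda(S)\subseteq\PP(R)$. Then $\lambda(\PP(S))\subseteq\PP(R)$.
\end{lemma}

\begin{proof}
Part (i) holds because $R_\pi$ is closed under inversion and conjugation. For (ii), choose a bound $f$ that serves for all elements of $\lambda(S)$, and let $u\in\PP(S)$ with bound $f'$. If $\pi$ is a $\C$-quotient of $F$ then $\pi\lambda$, as a map onto its image, is a $\C$-quotient of $E$, and $S_{\pi\lambda}\subseteq R_\pi^{\ast f}$. Hence $\pi\lambda(u)\in R_\pi^{\ast ff'}$.
\end{proof}

The next lemma is the criterion of \cite{GR} and \cite{G1}, in our notation. We include the proof.

\begin{lemma}\label{crit}
A group $\Gamma$ is $\C$-approximable if and only if $\PP(R)\subseteq\ker\theta$ for every homomorphism $\theta:F\to\Gamma$ and every finite set $R\subseteq\ker\theta$. In that case one may take $\delta_g=1$ for all $g\neq1$.
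\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is $\C$-approximable, and let $w\in\PP(R)$ with bound $f$. Fix a basis of $F$, and choose $n\geq1$ so that all words in $R\cup\{w\}$ have at most $n$ letters. Let $A$ be the image under $\theta$ of the set of all words with at most $n$ letters. Given $\varepsilon$, take $H,\ell,\phi$ as in (\ref{approx}), and define a homomorphism $\pi:F\to H$ by $\pi(x)=\phi(\theta(x))$ for $x$ in the basis.

If $y$ is a basis element or its inverse, then $\pi(y)$ is within $\varepsilon$ of $\phi(\theta(y))$. By induction, $\pi(u)$ is within $2j\varepsilon$ of $\phi(\theta(u))$ whenever $u$ has $j\leq n$ letters. So every element of $R_\pi$ has length at most $2n\varepsilon$, and
\[
\ell(\phi(\theta(w)))\leq2n(f+1)\varepsilon .
\]
As $\varepsilon$ is arbitrary, $\theta(w)=1$.

Conversely, let $A$ and $\varepsilon$ be given; we may assume that $1\in A$. Let $F$ be free on symbols $[g]$ for $1\neq g\in A^{\ast2}$, and put $[1]=1$. Define $\theta([g])=g$ and
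\[
R=\{[g][h][gh]^{-1}\mid g,h\in A\}.
\]
Fix an integer $f\geq1/\varepsilon$. If $1\neq g\in A$ then $[g]\notin\PP(R)$, so there is a $\C$-quotient $\pi_g$ with $\pi_g([g])\notin R_{\pi_g}^{\ast f}$. Let $\pi:F\to H$ be the $\C$-quotient with kernel $\bigcap_g\ker\pi_g$. Then $\pi([g])\notin R_\pi^{\ast f}$ for all these $g$.

For $h\in H$ let $j(h)\in\{0,1,\ldots,\infty\}$ be the least number of elements of $R_\pi$ with product $h$. Then $\ell(h)=\min\{1,j(h)/f\}$ is a length on $H$. Put $\phi(g)=\pi([g])$ for $g\in A^{\ast2}$ and $\phi(g)=1$ otherwise. Now (\ref{approx}) holds with $\delta_g=1$.
\end{proof}

Write $\widehat{E}$ for the pro-$\C$ completion of $E$. Since $\C$ contains all finite $p$-groups for some prime $p$, we may regard $E$ as a dense subgroup of $\widehat{E}$. The following is standard.

\begin{lemma}\label{open}
If $U$ is an open subgroup of $\widehat{E}$ then $U$ is the pro-$\C$ completion of $E_1=U\cap E$.
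\end{lemma}

\begin{proof}
The subgroup $E_1$ is dense in $U$, and $U$ is a pro-$\C$ group. So it is enough to show that each $M\vartriangleleft E_1$ with $E_1/M\in\C$ contains some $M_0\vartriangleleft E$ with $E/M_0\in\C$. Let $D$ be the core of $E_1$ in $E$, and let $M_0$ be the intersection of the finitely many conjugates of $M\cap D$ in $E$. Then $E/D$ and $D/M_0$ lie in $\C$, and hence so does $E/M_0$.
\end{proof}

Our main tool from finite group theory is the following case of a theorem of Nikolov and Segal. Here $[H,y]=\{[h,y]\mid h\in H\}$.

\begin{proposition}\label{comm}
\emph{(\cite{NS2}, Theorem 1.2)} Let $H$ be a finite group with a symmetric generating set $\{y_1,\ldots,y_r\}$. Then
\[
H'=\bigl([H,y_1]\cdots[H,y_r]\bigr)^{\ast f_1},
\]
where $f_1$ is bounded in terms of $r$ alone.
\end{proposition}

\section{Generators}\label{gens}

The hypothesis $w\in\QQ(R)$ concerns one element. We shall convert it into the bounded generation of a whole free group.

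\begin{proposition}\label{tower}
Let $w\in\QQ(R)$. Then there exist a free group $E$ of finite rank, a homomorphism $\lambda:E\to F$ and a finite set $S\subseteq E$ such that
\begin{enumerate}
\item[(i)] $w\in\lambda(E)$;
\item[(ii)] each element of $\lambda(S)$ is conjugate in $F$ to an element of $R$;
\item[(iii)] $S$ boundedly generates $E$.
\end{enumerate}
\end{proposition}

If $w=1$ we take $E=1$. So assume that $w\neq1$; we may also delete $1$ from $R$. Identify $F$ with the fundamental group of a graph $X_0$ having one vertex, and identify each element of $F$ with the reduced closed path that represents it. Paths in graphs are edge paths, $\overline{p}$ is the reverse of $p$, and $[p]$ is its homotopy class.

\medskip

\noindent\textbf{Definition.} A \emph{system} consists of
\begin{itemize}
\item a finite connected graph $X$ with a base vertex $v$, and a morphism of graphs $\mu:X\to X_0$;
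\item a closed path $\omega$ at $v$ with $\mu(\omega)=w$;
\item closed paths $\rho_1,\ldots,\rho_m$ in $X$, at arbitrary vertices and not necessarily distinct, with each $\mu(\rho_i)\in R$;
\end{itemize}
subject to the following condition. Put $E=\pi_1(X,v)$, choose paths $p_i$ from $v$ to the initial vertex of $\rho_i$, and put $s_i=[p_i\rho_i\overline{p_i}]$. Then there exist $x_1,\ldots,x_m\in\widehat{E}$ such that
\begin{equation}\label{star}
[\omega]\in\overline{\langle s_1^{x_1},\ldots,s_m^{x_m}\rangle},
\end{equation}
the closure being taken in $\widehat{E}$. Changing $p_i$ replaces $s_i$ by a conjugate, so the condition does not depend on the choice of these paths. The system is \emph{tight} if every vertex and edge of $X$ lies on one of $\omega,\rho_1,\ldots,\rho_m$.

\begin{lemma}\label{start}
There is a system on $X_0$.
\end{lemma}

\begin{proof}
Let $k$ be the bound for $w\in\QQ(R)$, and let $s_1,\ldots,s_m$ list the elements of $R$, each repeated $k$ times. For an open normal subgroup $M$ of $\widehat{F}$ put
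\[
T_M=\bigl\{(x_1,\ldots,x_m)\in\widehat{F}\times\cdots\times\widehat{F}\ \big|\ w\in M\langle s_1^{x_1},\ldots,s_m^{x_m}\rangle\bigr\}.
\]
This set is closed, and it is non-empty by the choice of $k$. Also $T_{M_1\cap M_2}\subseteq T_{M_1}\cap T_{M_2}$. By compactness some tuple lies in every $T_M$. It satisfies (\ref{star}) with $\omega=w$ and $\rho_i=s_i$.
\end{proof}

There are two ways to obtain new systems from a given one. The first is to discard paths that are not connected to $\omega$.

\begin{lemma}\label{prune}
Given a system on $X$, let $Y$ be the component containing $v$ of the subgraph $\omega\cup\rho_1\cup\cdots\cup\rho_m$. Then $\omega$, together with those $\rho_i$ that lie in $Y$, forms a tight system on $Y$.
\end{lemma}

\begin{proof}
Only (\ref{star}) needs checking. Put $E_Y=\pi_1(Y,v)$. For each vertex $y$ of $Y$ choose a path $q_y$ in $Y$ from $v$ to $y$, with $q_v$ trivial. Give an edge $e$ of $Y$ from $y$ to $z$ the label $[q_ye\overline{q_z}]\in E_Y$, and give every other edge of $X$ the label $1$. Multiplying the labels along closed paths at $v$ defines a homomorphism $\tau:E\to E_Y$, and $\tau([\omega])=[\omega]$.

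The element $\tau(s_i)$ is conjugate in $E_Y$ to the product of the labels along $\rho_i$. If $\rho_i$ lies in $Y$ and starts at $y$, this product is $[q_y\rho_i\overline{q_y}]$. Otherwise $\rho_i$ is disjoint from $Y$, and the product is $1$. Now extend $\tau$ to a continuous homomorphism $\widehat{E}\to\widehat{E_Y}$ and apply it to (\ref{star}).
\end{proof}

The second is to pass to a covering.

\begin{lemma}\label{lift}
Given a system on $X$, let $x_1,\ldots,x_m$ satisfy \emph{(\ref{star})}, and let $U$ be an open subgroup of $\widehat{E}$ containing every $s_i^{x_i}$. Let $(X_1,v_1)\to(X,v)$ be the finite connected covering corresponding to $E_1=U\cap E$. Then there are closed lifts $\omega',\rho_1',\ldots,\rho_m'$ of $\omega,\rho_1,\ldots,\rho_m$, with $\omega'$ based at $v_1$, that form a system on $X_1$.
\end{lemma}

\begin{proof}
We identify $\pi_1(X_1,v_1)$ with $E_1$. By (\ref{star}) we have $[\omega]\in E_1$, so the lift $\omega'$ of $\omega$ at $v_1$ is closed.

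Since $E$ is dense in $\widehat{E}$, we can write $x_i=t_iu_i$ with $t_i\in E$ and $u_i\in U$. Then
\[
s_i^{t_i}=(s_i^{x_i})^{u_i^{-1}}\in U\cap E=E_1 .
\]
Now $s_i^{t_i}=[q_i\rho_i\overline{q_i}]$ for some path $q_i$ starting at $v$. Let $q_i'$ be the lift of $q_i$ at $v_1$, and let $\rho_i'$ be the lift of $\rho_i$ starting at the end of $q_i'$. The lift of $q_i\rho_i\overline{q_i}$ at $v_1$ is closed, so its last portion is $\overline{q_i'}$. Therefore $\rho_i'$ is closed, and $s_i^{t_i}=[q_i'\rho_i'\overline{q_i'}]$.

Finally, (\ref{star}) says that $[\omega']$ lies in the closed subgroup of $U$ generated by the elements $(s_i^{t_i})^{u_i}$. By Lemma \ref{open} we have $U=\widehat{E_1}$, so this is the condition required on $X_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
Tight systems exist, by Lemmas \ref{start} and \ref{prune}. Consider those for which $m$ is least. Each has at most $|w|+m\max_{r\in R}|r|$ vertices, so among them we may choose one with as many vertices as possible. Keep the notation of the definition for this system, and let $K$ be the closed subgroup on the right of (\ref{star}). We claim that $K=\widehat{E}$.

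Suppose not. Then $K$ lies in a proper open subgroup $U$ of $\widehat{E}$. Lemma \ref{lift} gives a system on the corresponding covering $X_1$, and Lemma \ref{prune} then gives a tight system on a subgraph $Y$ of $X_1$. By the minimality of $m$, all of $\rho_1',\ldots,\rho_m'$ lie in $Y$. Since the system on $X$ is tight, the projection $Y\to X$ is surjective on vertices and on edges. By the choice of $X$ it is therefore bijective on vertices.

Two edges of $Y$ with the same image in $X$ now have the same initial vertex, so they coincide, because $X_1\to X$ is a covering. Thus $Y\to X$ is an isomorphism. It follows that every closed path at $v$ lifts to a closed path at $v_1$. Hence $E\leq U$, and so $U=\widehat{E}$, a contradiction. This proves the claim.

Put $S=\{s_1,\ldots,s_m\}$, and let $\lambda:E\to F$ be induced by $\mu$. Then (i) and (ii) hold by the definition of a system. Each $\C$-quotient $\pi:E\to H$ extends continuously to $\widehat{E}=K$, so $H$ is generated by the $m$ elements $\pi(s_i)^{\pi(x_i)}\in S_\pi$. This gives (iii).
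\end{proof}

We can already deduce Corollary \ref{lg}, in a sharper form.

\begin{proposition}\label{graded}
Let $\C$ be any full class. If every non-trivial finitely generated subgroup of $\Gamma$ has a non-trivial quotient in $\C$, then $\Gamma$ is $\C$-approximable.
\end{proposition}

\begin{proof}
Let $\theta:F\to\Gamma$ be a homomorphism, $R$ a finite subset of $\ker\theta$, and $w\in\PP(R)$. Then $w\in\QQ(R)$; take $E,\lambda,S$ as in Proposition \ref{tower}. Put $\Delta=\theta\lambda(E)$, a finitely generated subgroup of $\Gamma$ containing $\theta(w)$.

By (ii), $\theta\lambda$ kills $S$. By (iii), a $\C$-quotient of $E$ that kills $S$ is trivial. So $\Delta$ has no non-trivial quotient in $\C$, whence $\Delta=1$ and $\theta(w)=1$. The result follows by Lemma \ref{crit}.
\end{proof}

In particular, a locally indicable group is approximable by finite $p$-groups, for every prime $p$.

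\section{Products of conjugates}\label{prods}

From now on we assume that the full class $\C$ contains all finite soluble groups.

\begin{proposition}\label{genwidth}
If $S$ boundedly generates $E$ then $\PP(S)=E$.
\end{proposition}

\begin{proof}
Let $m$ be the bound, and let $\pi:E\to H$ be a $\C$-quotient. Then $H$ has a symmetric generating set consisting of at most $2m$ elements of $S_\pi$. For $y\in S_\pi$ and $h\in H$ we have
\[
[h,y]=(y^{-1})^hy\in S_\pi^{\ast2}.
\]
So Proposition \ref{comm} gives $H'\subseteq S_\pi^{\ast4mf_1}$, with $f_1$ depending only on $m$. Hence $E'\leq\PP(S)$.

The group $E/E'\langle S\rangle$ is finitely generated and abelian. Each of its finite quotients gives a $\C$-quotient of $E$ that kills $S$, and is therefore trivial. It follows that $E=E'\langle S\rangle$, and so $E=\PP(S)$ by Lemma \ref{funct}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
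We have to show that $\QQ(R)\subseteq\PP(R)$. Let $w\in\QQ(R)$, and take $E,\lambda,S$ as in Proposition \ref{tower}. Then $\lambda(S)\subseteq\PP(R)$, so Proposition \ref{genwidth} and Lemma \ref{funct}(ii) give
\[
w\in\lambda(E)=\lambda(\PP(S))\subseteq\PP(R),
\]
as required.
\end{proof}

Some hypothesis on $\C$ is needed here. If $\C$ is the class of $2$-groups, $F=\langle a\rangle$ and $R=\{a^3\}$, then $a$ lies in $\QQ(R)$ but not in $\PP(R)$.

\medskip

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that every non-trivial finitely generated subgroup of $\Gamma$ has a non-trivial $\C$-approximable quotient. Let $\theta:F\to\Gamma$ be a homomorphism, $R$ a finite subset of $\ker\theta$, and $w\in\PP(R)$. By Lemma \ref{crit} it is enough to show that $\theta(w)=1$.

Take $E,\lambda,S$ as in Proposition \ref{tower}, and put $\Delta=\theta\lambda(E)$. This is a finitely generated subgroup of $\Gamma$ containing $\theta(w)$. Let $\psi$ be a homomorphism from $\Delta$ to a $\C$-approximable group. Then $\psi\theta\lambda$ kills $S$, so it kills $\PP(S)$ by Lemma \ref{crit}. But $\PP(S)=E$ by Proposition \ref{genwidth}, so $\psi$ is trivial.

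Thus $\Delta$ has no non-trivial $\C$-approximable quotient. Hence $\Delta=1$ and $\theta(w)=1$.
\end{proof}

\section{Bounded alternating sections}

In this section we assume in addition that $\alpha$ is bounded on $\C$, and prove Theorem \ref{alpha}. Again the task is to find a bounded generating set. It will have two parts, one for the abelian quotient and one for the almost simple quotients.

For a finite group $H$, let $H_0$ be the intersection of all normal subgroups $M$ such that $H/M$ is almost simple (with $H_0=H$ if there are none).

\begin{proposition}\label{conjgen}
\emph{(\cite{NS2}, Theorem 1.1)} Let $H$ be a finite $d$-generator group, and suppose that
\[
H=H_0\langle y_1,\ldots,y_r\rangle=H'\langle y_1,\ldots,y_r\rangle .
\]
Then $H$ is generated by $rf_0$ conjugates of the $y_i$, where $f_0$ depends only on $r$ and $d$.
\end{proposition}

We also use three consequences of the classification; see \cite{NS2}, \S1.3 for the first and third. The second and third hold because the non-abelian simple groups in $\C$, with finitely many exceptions, are of Lie type and bounded rank.

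\begin{enumerate}
\item[(S1)] The outer automorphism group of a finite simple group is soluble, of derived length at most $3$.
\item[(S2)] There exists $n$ such that every non-abelian simple group in $\C$ embeds in $\mathrm{GL}_n$ over some field.
\item[(S3)] There exists $c$ such that $T=Y^{\ast c}$ whenever $T\in\C$ is a non-abelian simple group and $Y\neq\{1\}$ is a conjugacy class of $T$. (This follows from \cite{LS}, Theorem 1.1, since $\log|T|/\log|Y|$ is bounded.)
\end{enumerate}

By (S1), the third derived group $(H/H_0)'''$ is a subdirect product of non-abelian simple groups. It is therefore a direct product of such groups.

\begin{proposition}\label{noquot}
Let $N\vartriangleleft F$, and suppose that $F/N$ has no non-trivial quotient in $\C$. Then some finite subset $R$ of $N$ boundedly generates $F$.
\end{proposition}

\begin{proof}
Let $a_1,\ldots,a_d$ be a basis of $F$. The group $F/N$ is perfect, so $F=NF'''$. Hence there is an endomorphism $\sigma$ of $F$ that maps $F$ into $F'''$ and induces the identity on $F/N$.

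Take $n$ as in (S2). The entries of the matrices $u(g_1,\ldots,g_d)-1$, for $u\in N$ and generic invertible $n\times n$ matrices $g_i$, generate an ideal in the coordinate ring over $\mathbb{Z}$ of a product of $d$ copies of $\mathrm{GL}_n$. This ring is Noetherian. So there is a finite set $R_0\subseteq N$ such that every representation of $F$ of degree $n$, over any field, that kills $R_0$ also kills $N$. Put
\[
R=\{a_i\sigma(a_i)^{-1}\mid1\leq i\leq d\}\cup\sigma(R_0)\subseteq N .
\]

Let $\pi:F\to H$ be a $\C$-quotient. Write $\Sigma=(H/H_0)'''=T_1\times\cdots\times T_t$, where the $T_j\in\C$ are simple, and let $\beta:F\to\Sigma$ be induced by $\pi\sigma$. Denote its components by $\beta_j:F\to T_j$. If $\beta_j$ kills $R_0$ then it kills $N$; its image is then a quotient of $F/N$ lying in $\C$, so $\beta_j$ is trivial. Thus for each $j$ such that $\beta_j$ is non-trivial we can choose $r(j)\in R_0$ with $\beta_j(r(j))\neq1$.

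Fix $i$, and write $\beta(a_i)=\prod_{r\in R_0}g_r$, where $g_r$ is supported on the factors $T_j$ with $r(j)=r$. Then $g_r$ is trivial in each factor where $\beta(r)$ is trivial. Applying (S3) in each of the other factors, we see that $g_r$ is a product of $c$ conjugates of $\beta(r)$ in $\Sigma$. It follows that $\pi\sigma(a_i)$ is congruent modulo $H_0$ to a product of $c|R_0|$ elements of $R_\pi$.

Let $A\subseteq R_\pi$ be the set of all elements that occur in these $d$ products, and put
\[
B=\{\pi(a_i\sigma(a_i)^{-1})\mid1\leq i\leq d\}\subseteq R_\pi .
\]
Then $H=H'\langle B\rangle$, because $\sigma(a_i)\in F'$, and $H=H_0\langle A\cup B\rangle$. Also $|A\cup B|\leq d(1+c|R_0|)$. By Proposition \ref{conjgen}, $H$ is generated by conjugates of elements of $A\cup B$ whose number is bounded independently of $\pi$. These conjugates lie in $R_\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alpha}]
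The `if' half is Proposition \ref{graded}. For the converse, let $F/N$ be a finitely generated subgroup of a $\C$-approximable group, and suppose that it has no non-trivial quotient in $\C$. By Propositions \ref{noquot} and \ref{genwidth} there is a finite set $R\subseteq N$ with $\PP(R)=F$. Lemma \ref{crit} shows that $\PP(R)\subseteq N$. So $F/N$ is trivial.
\end{proof}

Corollary \ref{sol} is the case where $\C$ is the class of finite soluble groups, since a finitely generated group has a non-trivial finite soluble quotient exactly when it is not perfect.

\end{document}
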